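# A Square-Root Law for Verifying Frequency Statistics of Data Streams

Claude

*Autonomous unpublished manuscript*

## Abstract

A small-space client reads a stream of $m$ updates and wants the exact value of $\sum_i g(f_i)$, where $f_i$ is the frequency of item $i$. An untrusted server sends a proof, and the client never replies. Since this model was introduced in 2009, the best cost for general $g$ has been about $m^{2/3}$, against a lower bound of $\sqrt m$. Klauck and Prakash conjectured that the exponent $2/3$ is optimal even for counting distinct elements.

We prove that proof length and space $\tilde O(\sqrt m)$ suffice for every $g$. The scheme allows deletions, needs no public randomness, and depends only polylogarithmically on the universe size. It is optimal up to polylogarithmic factors for every fixed nonlinear $g$. For distinct elements, frequency moments and set disjointness, the whole proof can be sent after the stream. This refutes the conjecture. We also show that, under perfect completeness, two-message interactive proofs obey the same lower bound.

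## 1. Introduction

### 1.1 The problem

A stream consists of at most $m\ge2$ updates $(i,\delta)\in[U]\times\{+1,-1\}$. The frequency $f_i$ is the sum of the updates to item $i$. A *frequency statistic* is a quantity
$$G=\sum_{i\in[U]}g(f_i),\qquad g:\mathbb Z\to\mathbb Z .$$
Examples are the number $F_0$ of distinct elements, the moments $F_k=\sum_i f_i^k$, and the number of items of a given frequency.

Throughout, $\tilde O$ and $\tilde\Omega$ hide powers of $\log(mU)$, and logarithms are binary. The values of $g$ have at most $\operatorname{polylog}(mU)$ bits and are available by oracle. We may assume that $g(0)=0$ and that $g$ vanishes outside $[-m,m]$.

We use the annotated stream model of Chakrabarti, Cormode, McGregor and Thaler [CCMT]. In an *$(h,v)$-scheme*, a prover inserts a total of $h$ bits of annotation into the stream. The honest prover is online: it cannot see future updates. A verifier with private coins and $v$ bits of memory reads the annotated stream once, sends nothing, and outputs a value or rejects.

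- *Perfect completeness* means that the honest annotation always leads to the correct output.
- *Soundness error $\varepsilon$* means that, for every stream and every annotation, a wrong value is output with probability at most $\varepsilon$.

We call a scheme *terminal* if all annotation comes after the stream.

Sums of low-degree polynomials over a dense universe are well understood in this model. They underlie, for example, the matrix schemes of Daruki, Thaler and Venkatasubramanian [DTV]. Zero tests and thresholds have high degree, and for these [DTV] turn to many rounds of interaction. We determine what such statistics cost without interaction.

### 1.2 Previous results

- For integers $k\ge1$, [CCMT] verify $F_k$ with $hv=\tilde O(U)$.
- For general $g$ and $m=\Theta(U)$, they achieve $h,v=\tilde O(m^{2/3})$. Ghosh [Gh] improved this to $O(m^{2/3}\log m)$. To our knowledge this is the best previous bound, even for $F_0$ and for the maximum frequency $F_\infty$.
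- Gur and Raz [GR] obtain $hv=\tilde O(U)$ for $F_0$ in a stronger model, where soundness relies on trusted public randomness.
- Klauck and Prakash [KP] conjectured that, without such randomness, the exponent $2/3$ is optimal for terminal schemes for $F_0$.
- For large universes, Chakrabarti, Cormode, Goyal and Thaler [CCGT] verify $F_k$ and set disjointness with $h,v=\tilde O(m^{2/3})$. Their prover is randomized and speaks both before and after the stream. Their $m$ may be taken to be the size of the final support.
- The best lower bound for these problems is $hv=\tilde\Omega(m)$ [Kl, CCMT].

### 1.3 New results

**Theorem 1.** For every $g$ and every $1\le H\le\sqrt m$, the statistic $G$ has an $(\tilde O(H),\tilde O(m/H))$-scheme with a deterministic online prover, perfect completeness, and soundness error at most $1/m$. The function $g$ is needed only after the stream ends.

Alternatively, the prover can send $\tilde O(H)$ random bits before the stream and nothing during it. Completeness is then at least $1-1/m$, and soundness is unchanged.

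Taking $H=\sqrt m$ gives cost $\tilde O(\sqrt m)$ for $F_0$ with deletions, for the exact $\ell_1$ distance between two streams, and for empirical entropy to any inverse-polynomial precision. It also covers $F_\infty$: the prover names the maximum $T$ and proves how many items have $|f_i|\ge T$ and how many have $|f_i|>T$.

**Theorem 2.** For every $1\le H\le\sqrt m$, there are *terminal* $(\tilde O(H),\tilde O(m/H))$-schemes, with perfect completeness and soundness error at most $1/m$, for:

1. $F_0$ on insertion-only streams;
2. $F_k$ on arbitrary streams, for integers $1\le k\le\operatorname{polylog}(mU)$;
3. the intersection size of two sets of total size at most $m$.

Part 1 refutes the conjecture of [KP] in the model in which it was posed.

For the lower bound we also consider *two-message proofs*. After the stream, the verifier sends one message, which may depend arbitrarily on its memory and coins, and the prover replies.

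**Theorem 3.** Fix a function $g$ with $g(0)=0$ that is not of the form $g(f)=\lambda f$, and let $U\ge m$.

(a) Every $(h,v)$-scheme for $G$ with $h,v\ge1$ has $hv=\tilde\Omega(m)$.

(b) Suppose a two-message proof for $G$ has space $v$, a $\kappa$-bit verifier message, an $h$-bit reply, soundness error $1/3$, and completeness error at most $4^{-\kappa}/576$. Then
$$(h+1)(v+\kappa+\log m)=\Omega(m).$$

Part (a) is a standard consequence of [Kl]. Together with Theorem 1 it gives a dichotomy: **every fixed frequency statistic either is linear, and needs only a counter, or has optimal cost $h+v=\tilde\Theta(\sqrt m)$.**

Thaler [Th1] asked for an explicit function that requires superlogarithmic cost in two-message proofs. Earlier bounds [CCMTV] restrict how the verifier's message may depend on the input. Part (b) answers the question for perfectly complete proofs. For constant completeness error it remains open; see [BCHTV] for a barrier.

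**Scope.** Our $m$ counts updates, so the bounds of [CCGT] can still be better on long streams that mostly cancel. We do not obtain the optimal tradeoff for $H>\sqrt m$, or terminal schemes for all $g$. Given a suitable public prime, both parties run in time $\operatorname{poly}(m,\log U)$. We have not optimized running times or logarithmic factors.

### 1.4 Ideas

The standard method [LFKN, AW, CCMT] arranges the data in $p$ columns and interpolates each row by a polynomial. The verifier stores the value of each row at a secret point. Applying a function of degree $T$ to the entries then requires a proof of length about $pT$. Earlier schemes list the $m/T$ items of frequency above $T$ separately. Balancing $pT$, $m/T$ and the space $m/p$ gives $m^{2/3}$.

We make two changes.

First, our columns hold lists of updates rather than frequencies. Every update remains individually accessible to the algebra, so the prover can choose a low-degree duplicate test *after* the stream. This gives Theorem 2.

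Second, we split each frequency into pieces $y_0+y_1+\cdots$ with $|y_j|=\tilde O(2^j)$. The piece $y_j$ is read from a list that is shorter by a factor of $2^j$. We can afford to store this list using $2^j$ times as many polynomials per row, each of degree only $p/2^j$. An arbitrary function of $y_j$ has degree $\tilde O(2^j)$ in $y_j$, so the two factors cancel.

We draw on skip lists [Pu], counting from a sampled occurrence [AMS], isolation polynomials [VV, Ta], pessimistic estimators [Ra], and nonlinear verifier sketches [Th2, CGT].

## 2. Distributing updates among columns

Assume that $U$ is a power of two. Let $p$ be the power of two with $H\le p<2H$. We use the following consequence of the explicit dispersers of Ta-Shma, Umans and Zuckerman [TUZ], whose seed length and entropy loss are logarithmic in the input length.

**Fact.** There are $d,d'\le\operatorname{polylog}U$ and a polynomial-time computable map $\Gamma:[U]\times[d]\to[p]$ such that every $S\subseteq[U]$ with $|S|\ge d'p$ satisfies $|\Gamma(S\times[d])|\ge p/2$.

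Write $\Gamma(i)=\{\Gamma(i,w):w\in[d]\}$, and set
$$L=\lceil 4dm/p\rceil,\qquad J=\lceil\log L\rceil .$$
Then $p\le L=\tilde O(m/H)$ and $J\ge1$.

Call the elements of $[p]$ *columns*. All columns start open. An update $(i,\delta)$ produces one *record* $(c,i,\delta)$ for each open column $c\in\Gamma(i)$. A column closes when it receives its $L$-th record.

If all of $\Gamma(i)$ is already closed when the update arrives, the verifier puts $i$ in an *overflow set* $O$ and adds $\delta$ to an explicit counter $o_i$. Put $o_i=0$ for $i\notin O$.

At the end, order the columns by closing time. Columns that never close come last, and ties are broken by index. Call this order $\preceq$, and let $\operatorname{home}(i)$ be the last column of $\Gamma(i)$. Let $r_{c,i}$ be the sum of the signs of the records of $i$ in column $c$. Finally, put
$$g_o(r)=g(r+o)-g(o).$$

**Lemma 4.** We have $|O|<d'p$, and
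$$G=\sum_{i\in O}g(o_i)+\sum_{c\in[p]}\ \sum_{\substack{i\text{ has a record in }c\\ \operatorname{home}(i)=c}}g_{o_i}(r_{c,i}).\tag{1}$$

*Proof.* There are at most $dm$ records, so at most $dm/L\le p/4$ columns close. All neighbours of $O$ are closed. The Fact therefore gives $|O|<d'p$.

An update to $i$ that arrives while $\operatorname{home}(i)$ is open is recorded there and does not overflow. An update that arrives later finds all of $\Gamma(i)$ closed and overflows. Hence $f_i=r_{\operatorname{home}(i),i}+o_i$, and item $i$ contributes exactly $g(f_i)$ to (1). ∎

The verifier stores the column sizes, the closing times and the overflow counters in $\tilde O(p)$ bits.

## 3. Splitting frequencies into pieces

The verifier buffers the records in batches of $L$, the last of which may be shorter. There are at most $p$ batches. It sorts each batch by column and then by item.

The prover, having seen the batch, sends an *offset* $\theta\in\{0,\dots,2^J-1\}$. The $u$-th record of the sorted batch receives the *level*
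$$\max\{j\le J:\ 2^j\text{ divides }u+\theta\}.$$
From now on, records are ordered by batch and then by sorted position.

Let $\mathcal L_{c,j}$ be the list of records of column $c$ that have level at least $j$. Thus $\mathcal L_{c,0}$ contains all records of $c$, and $\mathcal L_{c,J+1}$ is empty.

Let $t_j(c,i)$ be the first record of item $i$ in $\mathcal L_{c,j}$. Let $N_j(c,i)$ be the sum of the signs of *all* records of $i$ in column $c$ from $t_j(c,i)$ onward, including that record. Put $N_j(c,i)=0$ if $t_j(c,i)$ does not exist. Define
$$y_j(c,i)=N_j(c,i)-N_{j+1}(c,i).$$
For any offsets whatsoever,
$$r_{c,i}=\sum_{j=0}^J y_j(c,i),\qquad |y_j(c,i)|\le L.\tag{2}$$

Set
$$\Phi_0=Jp(U+1),\quad K=\lceil\log(m\Phi_0)\rceil,\quad L_j=\lfloor 2L/2^j\rfloor+K,\quad B_j=6K2^j .$$

**Lemma 5.** A deterministic online prover can choose the offsets so that, for all $c,i$ and $0\le j\le J$,
$$|\mathcal L_{c,j}|\le L_j,\qquad |y_j(c,i)|\le B_j.\tag{3}$$
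For each fixed stream, independent uniform offsets satisfy (3) with probability at least $1-1/m$.

*Proof.* Let $n(c)$ and $n(c,i)$ count the records processed so far with the given column, or column and item. Let $n_j(c)$ and $n_j(c,i)$ count those of level at least $j$. Consider
$$\Phi=\sum_{j=1}^J\Big(\sum_c 2^{n_j(c)}e^{-n(c)/2^j}+\sum_{c,i}2^{-n_j(c,i)}e^{n(c,i)/2^{j+1}}\Big).$$
Initially $\Phi=\Phi_0$.

In a sorted batch, the records of a column form an interval, and so do the records of a pair $(c,i)$. Take an interval of length $k$, and write $x=k/2^j=a+\phi$ with $a$ an integer and $0\le\phi<1$. For uniform $\theta$, the number $Y$ of its records of level at least $j$ is $a+1$ with probability $\phi$, and $a$ otherwise. Thus
$$\mathbb E\,2^{Y}=2^a(1+\phi)\le e^{x},\qquad \mathbb E\,2^{-Y}=2^{-a}(1-\phi/2)\le e^{-x/2}.$$

So a uniform offset does not increase $\Phi$ in expectation, and the prover can always choose an offset that does not increase $\Phi$. With independent uniform offsets, $\Phi$ is a nonnegative supermartingale, and it ever exceeds $m\Phi_0$ with probability at most $1/m$. It therefore suffices to deduce (3) from the condition that $\Phi\le 2^K$ after every batch.

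For $j\ge1$, the column terms give $n_j(c)\le K+(\log e)L/2^j$, and hence $n_j(c)\le L_j$. For $j=0$ this bound is immediate.

Now let $j\ge1$. If $n_j(c,i)=0$ at the end of a batch, the corresponding term gives $n(c,i)\le K2^{j+1}$. Within the batch that contains $t_j(c,i)$, fewer than $2^j$ records of $(c,i)$ precede it. Hence at most $3K2^j$ records of $(c,i)$ precede $t_j(c,i)$. If $t_j(c,i)$ does not exist, this bounds the total number of records of $(c,i)$.

For $j<J$, the piece $y_j(c,i)$ sums only records that precede $t_{j+1}(c,i)$, when the latter exists. In either case $|y_j(c,i)|\le 3K2^{j+1}=B_j$. Finally, $|y_J(c,i)|\le L\le B_J$. ∎

The prover needs only finite precision. Losing a factor of $1+1/(2p)$ in each batch keeps $\Phi\le2\Phi_0\le2^K$.

The verifier stores all list lengths and rejects if some $|\mathcal L_{c,j}|$ exceeds $L_j$. The bound on the pieces will be checked algebraically.

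## 4. The sketch

We work in $\mathbb F_q$, for a prime $q$ of $\operatorname{polylog}(mU)$ bits specified in Section 6. Identify the columns with $1,\dots,p\in\mathbb F_q$. Before the stream, the verifier picks a secret uniform $\tau\in\mathbb F_q$.

Let $\operatorname{name}(i)\in\{0,1\}^b$ be the binary encoding of $(i,\Gamma(i,1),\dots,\Gamma(i,d))$, so that $b=\log U+d\log p$. For vectors of equal length, put
$$\operatorname{EQ}(x,x')=\prod_w\big(x_wx'_w+(1-x_w)(1-x'_w)\big).$$
On Boolean vectors this is the indicator of $x=x'$.

For each $0\le j\le J$, partition the columns into at most $2^j$ *groups*, each of size at most $\lceil p/2^j\rceil$. Let $\Lambda_{c,j}(z)$ be the Lagrange polynomial that equals $1$ at $c$ and $0$ at the other columns of its level-$j$ group. Then
$$\deg\Lambda_{c,j}\le p/2^j .$$

For each level $j$, each group of that level, and each position $\alpha\in[L_j]$, we keep a vector of $b$ *name polynomials* and one *counter polynomial*. All start at zero. Write $I_{c,j,\alpha}(z)$ and $C_{c,j,\alpha}(z)$ for those of the group containing $c$. Columns in the same group share these polynomials.

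A record $(c,i,\delta)$ of level $\ell$ is processed in two steps.

1. For each $j\le\ell$, append the record to $\mathcal L_{c,j}$. If its position there is $\alpha$, set
$$I_{c,j,\alpha}\leftarrow I_{c,j,\alpha}+\Lambda_{c,j}\cdot\operatorname{name}(i).$$
2. For every $j\le J$ and every $\alpha$ up to the current length of $\mathcal L_{c,j}$, set
$$C_{c,j,\alpha}\leftarrow C_{c,j,\alpha}+\delta\,\Lambda_{c,j}\cdot\operatorname{EQ}\big(I_{c,j,\alpha},\operatorname{name}(i)\big).$$

The verifier stores neither the lists nor the polynomials. It performs these updates on their values at $z=\tau$.

**Lemma 6.** The values at $\tau$ occupy $\tilde O(L)$ bits. Moreover,
$$\deg I_{c,j,\alpha}\le p/2^j,\qquad \deg C_{c,j,\alpha}\le(b+1)p/2^j .$$
If the $\alpha$-th record of $\mathcal L_{c,j}$ has item $i$, then $I_{c,j,\alpha}(c)=\operatorname{name}(i)$, and $C_{c,j,\alpha}(c)$ is the sum of the signs of all records of $(c,i)$ from that record onward.

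*Proof.* Since $2^J\le2L$, the number of stored field elements is at most
$$(b+1)\sum_{j=0}^J2^jL_j\le(b+1)(J+1)(2L+2KL).$$
The degree bounds follow from the two update rules.

A record of another column $c'$ in the same group does not change any value at $c$, because $\Lambda_{c',j}(c)=0$. So $I_{c,j,\alpha}(c)$ is written exactly once, when position $\alpha$ of $\mathcal L_{c,j}$ is filled. Starting with that record, each record of column $c$ adds its sign to $C_{c,j,\alpha}(c)$ exactly when the names agree. ∎

## 5. Reading the sketch with low-degree polynomials

Fix a column $c$ and omit it from the subscripts of $I$ and $C$. Positions at level $j$ now range over $1,\dots,|\mathcal L_{c,j}|$. We build polynomials in $z$ whose values at $z=c$ have a combinatorial meaning.

### 5.1 First occurrences

Say that a set $S\subseteq[L]$ *isolates* $T\subseteq[L]$ if $|S\cap T|=1$.

**Lemma 7.** There is $s=O(J\log(Jdm))$ with the following property. For any collection of at most $(J+1)dm$ nonempty subsets of $[L]$, some sequence $\mathcal S$ of $s$ sets contains a set isolating each of them. It has a description of $\operatorname{polylog}(mU)$ bits that allows efficient membership tests.

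*Proof.* Embed $[L]$ in $\mathrm{GF}(2^{J+1})$. For an affine map $\varphi(x)=ax+a'$ and $1\le k\le J+1$, let $S_{\varphi,k}$ consist of those $x\in[L]$ for which the first $k$ bits of $\varphi(x)$ vanish.

Given a nonempty $T$, choose $k$ with $\lambda=|T|2^{-k}\in(1/4,1/2]$. For random $\varphi$, pairwise independence gives
$$\Pr[\,|S_{\varphi,k}\cap T|=1\,]\ge\lambda-\lambda^2\ge3/16 .$$
So some map handles at least a $3/16$ fraction of any collection of sets. Choose $O(\log(Jdm))$ maps greedily, and include all $J+1$ sets of each. ∎

After the stream, the prover sends one such $\mathcal S$ for use in all columns. The honest prover applies Lemma 7 to the following sets: for each entry of each list, the set of earlier positions in that list with the same item, if it is nonempty.

Define
$$A_{j,\alpha}=\prod_{S\in\mathcal S}\Big(1-\sum_{\beta\in S,\ \beta<\alpha}\operatorname{EQ}(I_{j,\beta},I_{j,\alpha})\Big),$$
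$$E_c=\sum_{j,\alpha}A_{j,\alpha}^2\sum_{\beta<\alpha}\operatorname{EQ}(I_{j,\beta},I_{j,\alpha}).$$
Then $\deg A_{j,\alpha}\le2bsp$.

**Lemma 8.** Let $q>(J+1)L^{2s+2}$. The honest $\mathcal S$ gives $E_c(c)=0$. For any $\mathcal S$, if $E_c(c)=0$, then $A_{j,\alpha}(c)$ equals $1$ when position $\alpha$ is the first occurrence of its item in $\mathcal L_{c,j}$, and $0$ otherwise.

*Proof.* At a first occurrence, every factor of $A_{j,\alpha}(c)$ is $1$, and the corresponding term of $E_c(c)$ vanishes. At any other occurrence, the honest $\mathcal S$ makes some factor of $A_{j,\alpha}(c)$ zero. This proves the first claim.

For arbitrary $\mathcal S$, evaluate the formulas over the integers at the Boolean vectors $I_{j,\alpha}(c)$. Then $|A_{j,\alpha}(c)|\le L^s$. So $E_c(c)$ is a sum of nonnegative integers with total at most $(J+1)L^{2s+2}<q$. If it vanishes modulo $q$, every term vanishes. This forces $A_{j,\alpha}(c)=0$ at every occurrence other than a first one. ∎

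### 5.2 Functions of one piece

Let $\rho$ be a position of $\mathcal L_{c,0}$, and let $i_\rho$ be its item. For $0\le j\le J+1$, define
$$W_{\rho,j,\alpha}=A_{j,\alpha}\operatorname{EQ}(I_{j,\alpha},I_{0,\rho})\quad(\alpha\ge1),\qquad W_{\rho,j,0}=1-\sum_{\alpha\ge1}W_{\rho,j,\alpha}.$$
The extra position $0$ stands for "no occurrence", and we put $C_{j,0}=0$. For a univariate polynomial $\psi$ and $0\le j\le J$, define
$$[\psi]_{\rho,j}=\sum_{\alpha,\beta\ge0}W_{\rho,j,\alpha}\,W_{\rho,j+1,\beta}\;\psi(C_{j,\alpha}-C_{j+1,\beta}).$$
The selectors $W$ stay outside $\psi$. Thus $\psi$ is applied only to counters, whose degree is small.

**Lemma 9.** We always have
$$\deg[\psi]_{\rho,j}\le4b(s+1)p+\frac{\deg\psi}{2^j}(b+1)p .$$
If $E_c(c)=0$, then $[\psi]_{\rho,j}(c)=\psi(y_j(c,i_\rho))$.

*Proof.* Each $W$ has degree at most $2b(s+1)p$, so the degree bound follows from Lemma 6.

Suppose $E_c(c)=0$. By Lemma 8, the vector $(W_{\rho,j,\alpha}(c))_{\alpha\ge0}$ has a single $1$ and zeros elsewhere. The $1$ is at the position of $t_j(c,i_\rho)$, or at $0$ if there is no such record. By Lemma 6, the counter at that position has value $N_j(c,i_\rho)$ at $c$. The same holds at level $j+1$. The only surviving term is therefore $\psi(N_j-N_{j+1})=\psi(y_j)$. ∎

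### 5.3 Checking that the pieces are small

Define
$$R_{c,j}=\sum_\rho[\,y\mapsto y^{2J}\,]_{\rho,j}.$$
Let $q>L^{2J+1}$, and suppose $E_c(c)=0$. By (2) and Lemma 9, the least nonnegative residue of $R_{c,j}(c)$ is the integer $\sum_\rho y_j(c,i_\rho)^{2J}$. The verifier will require this residue to satisfy
$$R_{c,j}(c)\le L\,B_j^{2J}.\tag{4}$$
Condition (3) implies (4). Conversely, since $L\le2^J$, condition (4) implies
$$|y_j(c,i_\rho)|\le2B_j\quad\text{for every }\rho.\tag{5}$$

### 5.4 Arbitrary functions of the frequency

For each integer $|k|\le2B_j$, let $\Delta_{j,k}$ be the polynomial of degree $4B_j$ that equals $1$ at $k$ and $0$ at the other integers of $[-2B_j,2B_j]$. It exists provided $q>4B_J$. Since $4B_j/2^j=24K$, Lemma 9 gives a bound independent of the level:
$$\deg[\Delta_{j,k}]_{\rho,j}\le\big(4b(s+1)+24K(b+1)\big)p.\tag{6}$$

For *any* function $\psi:\mathbb Z\to\mathbb Z$, define
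$$V_\rho[\psi]=\sum_{\substack{k_0,\dots,k_J\\ |k_j|\le2B_j}}\psi(k_0+\dots+k_J)\prod_{j=0}^J[\Delta_{j,k_j}]_{\rho,j}.\tag{7}$$
Its degree is at most $J+1$ times the bound in (6).

Suppose $E_c(c)=0$ and (5) holds for all $j$. At $z=c$, the product in (7) is $1$ for the tuple $k_j=y_j(c,i_\rho)$ and $0$ for every other tuple. By (2),
$$V_\rho[\psi](c)=\psi(r_{c,i_\rho}).\tag{8}$$

It remains to count each item once. For a name vector $x$, let $x^{(w)}$ be the block that encodes $\Gamma(i,w)$. Put
$$\operatorname{Home}_c(x)=\prod_{w=1}^d\ \sum_{c'\preceq c}\operatorname{EQ}\big(x^{(w)},\operatorname{bin}(c')\big),$$
where $\operatorname{bin}$ is the binary encoding of columns. This polynomial has degree at most $b$ in $x$. If $c\in\Gamma(i)$, its value at $\operatorname{name}(i)$ is the indicator of $\operatorname{home}(i)=c$. Define
$$P_c=\sum_\rho A_{0,\rho}\operatorname{Home}_c(I_{0,\rho})\Big(V_\rho[g]+\sum_{i\in O}\operatorname{EQ}\big(I_{0,\rho},\operatorname{name}(i)\big)\,V_\rho[g_{o_i}-g]\Big).\tag{9}$$

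**Lemma 10.** If $E_c(c)=0$ and (4) holds for all $j$, then $P_c(c)$ is congruent modulo $q$ to the contribution of column $c$ to (1).

*Proof.* At $z=c$, the first two factors in (9) select exactly one position $\rho$ for each item that is recorded in $c$ and has home $c$. By (8), the bracket equals $g_{o_{i_\rho}}(r_{c,i_\rho})$. For $i_\rho\notin O$ this uses $g_0=g$. ∎

## 6. Proof of Theorem 1

Level $0$ has a single group, so the $\Lambda_{c,0}$ form the Lagrange basis on all columns. Define
$$E=\sum_c\Lambda_{c,0}E_c,\qquad R_j=\sum_c\Lambda_{c,0}R_{c,j},\qquad P=\sum_c\Lambda_{c,0}P_c .$$
Then $E(c)=E_c(c)$, $R_j(c)=R_{c,j}(c)$ and $P(c)=P_c(c)$. By Section 5, all these polynomials have degree at most some
$$D=O\big(bJ(s+K)p\big)=\tilde O(H),$$
where $D\ge p$ does not depend on $q$. Fix a prime $q$ of $\operatorname{polylog}(mU)$ bits with
$$q>\max\big\{(J+1)L^{2s+2},\ L^{2J+1},\ 4B_J,\ 2mM,\ mD\big\},$$
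where $M$ is the a priori bound on $|g|$.

**The scheme.** During the stream, the parties follow Sections 2–4. Afterwards the prover sends $\mathcal S$ and polynomials $\hat E,\hat R_0,\dots,\hat R_J,\hat P$ of degree at most $D$. The verifier rejects unless all of the following hold.

1. Each of these polynomials agrees at $\tau$ with its counterpart among $E,R_0,\dots,R_J,P$.
2. $\hat E(c)=0$ for every column $c$.
3. For all $c$ and $j$, the least nonnegative residue of $\hat R_j(c)$ is at most $LB_j^{2J}$.

If they hold, it outputs the representative in $(-q/2,q/2)$ of
$$\sum_{i\in O}g(o_i)+\sum_c\hat P(c).$$

**Completeness.** The honest prover chooses the offsets by Lemma 5 and $\mathcal S$ by Lemma 7, and sends the true polynomials. No list is too long. Check 1 holds trivially, check 2 holds by Lemma 8, and check 3 holds by (3). By Lemmas 4 and 10, the output is congruent to $G$. It equals $G$ because $|G|\le mM<q/2$.

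If all offsets are instead chosen uniformly and sent before the stream, the same argument succeeds with probability at least $1-1/m$.

**Soundness.** Fix the stream and an arbitrary well-formed annotation for which no list is too long. The records, the levels, and all true and claimed polynomials are then fixed independently of $\tau$.

If some claimed polynomial differs from the true one, check 1 passes with probability at most $D/q\le1/m$. If all are true and checks 2 and 3 pass, Lemma 10 applies to every column and the output is $G$. This argument does not assume that the offsets or $\mathcal S$ were chosen honestly.

**Annotation length.** There are at most $p$ offsets of $J$ bits, one description of $\mathcal S$, and $(J+3)(D+1)$ field elements. The total is $\tilde O(H)$ bits.

**Space.** The buffer, the explicit tables, the sketch and the entire annotation fit in $\tilde O(L+p)=\tilde O(m/H)$ bits.

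For check 1, the verifier evaluates the formulas of Section 5 at $\tau$, one pair $(c,\rho)$ at a time. To evaluate (7), it convolves the $J+1$ arrays $\big([\Delta_{j,k}]_{\rho,j}(\tau)\big)_k$ and takes the inner product of the result with $\psi$. These arrays have total length $O(KL)$, so this takes $\tilde O(L)$ space and polynomial time. Every other formula is a constant-depth nesting of sums and products over polynomial-size ranges, and needs only a constant number of accumulators and indices.

Apart from the bound $M$, the function $g$ enters only in (9) and in the output. It can therefore be chosen after the stream. ∎

## 7. Proof of Theorem 2

Use the routing of Section 2, give every record level $0$, and keep only level $0$ of the sketch. There are no batches or offsets, so nothing is sent before the stream ends. Lemmas 4, 6, 7 and 8 apply with $j=0$ only. We drop the polynomials $R_j$ and check 3, and we simplify $P_c$.

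**Distinct elements.** In an insertion-only stream, the items that occur are those in $O$ together with those recorded in their home column. Put
$$P_c=\sum_\rho A_{0,\rho}\operatorname{Home}_c(I_{0,\rho})\Big(1-\sum_{i\in O}\operatorname{EQ}\big(I_{0,\rho},\operatorname{name}(i)\big)\Big).$$
If $E_c(c)=0$ for all $c$, then Lemma 8 gives $F_0\equiv|O|+\sum_cP_c(c)\pmod q$.

**Moments.** For $g(f)=f^k$, both $g$ and $g_o-g$ are polynomials of degree at most $k$. In (9), replace $V_\rho[\psi]$ by $\psi(C_{0,\rho})$, which has degree at most $k(b+1)p$. If $E_c(c)=0$, only first occurrences contribute to $P_c(c)$. For these, $C_{0,\rho}(c)=r_{c,i_\rho}$ by Lemma 6. So the conclusion of Lemma 10 holds.

In both cases $E$ and $P$ have degree at most some $D=\tilde O(H)$. With this $D$, the analysis in Section 6 applies unchanged.

**Intersections.** If the stream lists the elements of sets $X$ and $Y$, then $|X\cap Y|=|X|+|Y|-F_0$. ∎

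## 8. Proof of Theorem 3

Since $g$ is nonlinear, there is an integer $a$ with
$$\gamma=g(a+2)-2g(a+1)+g(a)\ne0 .$$
Let $n=\lfloor m/(|a|+2)\rfloor$, and assume $n\ge2$.

Alice and Bob hold sets $X,Y\subseteq[n]$. Alice's part of the stream gives every item of $[n]$ frequency $a$ and then inserts $X$. Bob's part inserts $Y$. Then
$$G=n\,g(a)+(|X|+|Y|)\big(g(a+1)-g(a)\big)+\gamma\,|X\cap Y|.\tag{10}$$
Alice sends Bob the verifier's memory and $|X|$. Bob can then continue the run and convert its output into a value of $|X\cap Y|$.

**(a)** This gives a Merlin–Arthur protocol for disjointness. Its proof has $O(h\log m)$ bits, including the positions of the annotations, and its communication is $v+O(\log m)$. In every such protocol, the product of proof length and communication is $\Omega(n)$ [Kl, CCMT].

**(b)** The argument removes the prover by comparing runs in which the verifier sends the same message. A related idea is used for conditional disclosure of secrets in [AV].

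Say that a run *accepts* if it outputs a value that corresponds under (10) to an even intersection size. Run $t=50(h+1)$ independent copies of the verifier on the same stream. Let $\mathcal T$ be the event that

- all copies send the same message, and
- every possible reply makes fewer than $t/2$ copies accept.

Put $\eta=\tfrac12(6\cdot2^\kappa)^{-t}$.

*Suppose $|X\cap Y|$ is odd.* Let $\pi_\mu$ be the probability that the verifier sends $\mu$. Let $\sigma_\mu$ be the largest acceptance probability of any reply, conditioned on $\mu$ being sent. Soundness gives $\sum_\mu\pi_\mu\sigma_\mu\le1/3$.

By Markov's inequality, the messages with $\sigma_\mu\le2/5$ have total probability at least $1/6$. One of them has $\pi_\mu\ge2^{-\kappa}/6$. Conditioned on all copies sending this message, the copies remain independent. By Hoeffding's inequality and a union bound, some reply makes at least $t/2$ of them accept with probability at most $2^he^{-t/50}\le1/2$. Hence $\Pr[\mathcal T]\ge\eta$.

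*Suppose $|X\cap Y|$ is even.* Fix a deterministic prover strategy for this input that fails with probability $\varepsilon\le4^{-\kappa}/576$. On the event $\mathcal T$, this strategy gives every copy the same reply, so more than half of the copies fail. Hence
$$\Pr[\mathcal T]\le2^t\varepsilon^{t/2}\le(12\cdot2^\kappa)^{-t}\le\eta/2 .$$

Now choose $X$ and $Y$ uniformly and independently. Their intersection is odd with probability at least $3/8$. Therefore
$$\Pr[\mathcal T\text{ and odd}]-\Pr[\mathcal T\text{ and even}]\ge\tfrac38\eta-\tfrac5{16}\eta=\eta/16 .$$
Fix the coins of all copies so that this inequality still holds.

Bob can decide $\mathcal T$ from $Y$, the $t$ memory states and $|X|$, by trying all replies. So $\mathcal T$ is a disjoint union of at most $(n+1)2^{tv}$ combinatorial rectangles.

The matrix $\big((-1)^{|X\cap Y|}\big)_{X,Y}$ has operator norm $2^{n/2}$. Each rectangle therefore contributes at most $2^{-n/2}$ to the difference above. Thus
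$$\eta/16\le(n+1)\,2^{tv-n/2},$$
which gives
$$n/2\le t(v+\kappa+3)+\log(n+1)+5 .$$
Since $t=50(h+1)$ and $n=\Omega(m)$, part (b) follows. ∎
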